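\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rmk}{Remark}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\e}{\varepsilon}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\tr}{Tr}
\allowdisplaybreaks

\begin{document}

\title[The fine particle limit]{On the fine particle limit problem for the Vlasov-Navier-Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the 2-D inhomogeneous Navier-Stokes equations from the Vlasov-Navier-Stokes equations, globally in time, as the relaxation time of the particles tends to zero. The data may be large and far from monokinetic, and the particle density may be discontinuous. The main step is a bound on the particle density which is uniform in time and in the relaxation time. For nearly monokinetic data on the torus in dimension two or three, we obtain a convergence rate on any time interval where the limit system has a strong solution. This rate is uniform in the density of the carrier fluid, so that Lions's density patch surrounded by vacuum is obtained as a limit of particle clouds. The proof adapts to the drag force the method of Hao, Shao, Wei and Zhang for the density patch problem.
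\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega$ be $\R^2$ or the torus $\T^d=\R^d/\mathbb Z^d$, $d=2,3$. A thin spray in $\Omega$ is described by the Vlasov-Navier-Stokes equations
\begin{equation}\label{VNS}
\left\{
\begin{array}{l}
\pa_tf+v\cdot\na_xf+\e^{-1}\dive_v\big((u-v)f\big)=0,\\[2pt]
\delta(\pa_tu+u\cdot\na u)-\Delta u+\na P=F:=\e^{-1}\int_{\R^d}(v-u)f\,dv,\\[2pt]
\dive u=0,\\[2pt]
(f,u)|_{t=0}=(f_0,u_0).
\end{array}
\right.
\end{equation}
Here $f(t,x,v)\geq0$ is the distribution of the particles and $\e\in(0,1/2]$ is their relaxation time. The carrier fluid has velocity $u$, pressure $P$ and constant density $\delta\in(0,1]$. The usual normalization is $\delta=1$. We write $\rho=\int f\,dv$ and $j=\int vf\,dv$.

Global weak solutions were constructed by Anoshchenko and Boutet de Monvel-Berthier \cite{AB} and by Boudin, Desvillettes, Grandmont and Moussa \cite{BDGM}. Han-Kwan, Miot, Moussa and Moyano \cite{HMMM} proved their uniqueness in dimension two. On $\T^3$, Han-Kwan, Moussa and Moyano \cite{HMM} showed that solutions close to equilibrium have bounded density and become monokinetic exponentially fast. On $\T^2$, Danchin and Shou \cite{DS} obtained an algebraic rate for large data, and an exponential rate when $f_0$ is small. See \cite{D,LSZ} for related results on strong solutions.

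\subsection{The fine particle limit problem}

When $\e\to0$, friction forces the particles to move with the fluid, while their inertia remains of order one. This is called the fine particle regime. Formally, $f$ concentrates on $\{v=\bar u(t,x)\}$ with density $\bar\rho$, and if $\delta\to\bar\delta$, then
\begin{equation}\label{INS}
\left\{
\begin{array}{l}
\pa_t\bar\rho+\bar u\cdot\na\bar\rho=0,\\[2pt]
(\bar\delta+\bar\rho)(\pa_t\bar u+\bar u\cdot\na\bar u)-\Delta\bar u+\na\bar P=0,\\[2pt]
\dive\bar u=0.
\end{array}
\right.
\end{equation}
These are the inhomogeneous Navier-Stokes equations with density $\bar\delta+\bar\rho$; see \cite{BDM,HM} for the formal limit.

The system \eqref{INS} is now well understood in dimension two. Lions \cite{PL} constructed global weak solutions for bounded densities. Strong solutions with vacuum were obtained by Danchin and Mucha \cite{DM} on bounded domains and the torus, and by Hao, Shao, Wei and Zhang \cite{HSWZ1} on $\R^2$. The latter authors also proved that Lions's solution on $\R^2$ is unique when the density has a positive lower bound \cite{HSWZ2}. Further results for rough velocities are in \cite{SV,V,W}.

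Much less is known about the passage from \eqref{VNS} to \eqref{INS}. Goudon, Jabin and Vasseur \cite{GJV} studied hydrodynamic limits with Brownian motion of the particles, which supplies an entropy and changes the limit system. Without diffusion, limits in which the inertia of the particles disappears were justified by Jabin \cite{J}, H\"ofer \cite{Ho}, Han-Kwan and Michel \cite{HM} and Ertzbischoff \cite{E}. The work closest to ours is \cite{HM}, where the fine particle limit is also proved on $\T^3$, for prepared data and under smallness conditions.

The obstruction for large data is the possible concentration of particles. The maximum of $f$ grows like $e^{dt/\e}$, and the energy bounds $\rho$ only in $L^1$. This is not enough to pass to the limit in $\rho u$. To our knowledge, the following problem has remained open, although both systems are globally well-posed in the plane.
\smallskip

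{\it For arbitrary large data, not prepared in any way, do the solutions of the 2-D system \eqref{VNS} converge to a solution of \eqref{INS} for all times as $\e\to0$?}

\subsection{Main results}

Throughout the paper we assume
\begin{equation}\label{data}
u_0\in H^{d/2}(\Omega),\quad \dive u_0=0,\quad f_0\geq0,\quad (1+|v|)^kf_0\in L^1\cap L^\infty\ \text{ for all }k.
\end{equation}
A solution of \eqref{VNS} means a global Leray solution; see Subsection \ref{sec:fixed}. The data may depend on $\e$. Our constants depend on them only through the number $M\geq1$ in the following condition.

\begin{itemize}
\item[(H)] There exist $w_0\in C^1(\Omega;\R^d)$ and $g\in L^1(\R^d)$ such that $f_0(x,v)\leq g(v-w_0(x))$ and
\[
\|u_0\|_{H^{d/2}}+\|g\|_{L^1}+\sqrt\e\,\|\na w_0\|_{L^\infty}+\iint(1+|v|^8)f_0\,dxdv\leq M.
\]
\end{itemize}
Every fixed datum \eqref{data} satisfies (H) with $w_0=0$ and with $M$ independent of $\e$. The field $w_0$ serves to include nearly monokinetic data.

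Our first result rules out concentration for all times.

\begin{thm}\label{thm:bound}
Let $\Omega=\R^2$ or $\T^2$, let $\delta=1$, and assume (H). There exist $\e_0,C>0$ depending only on $M$ such that for $\e\leq\e_0$ the solution of \eqref{VNS} satisfies
\begin{equation}\label{rho-bound}
\|\rho\|_{L^\infty(\R^+\times\Omega)}\leq\big(1+C|\ln\e|^{-\frac1{20}}\big)\|g\|_{L^1}
\end{equation}
and, with $\dot u=\pa_tu+u\cdot\na u$,
\begin{equation}\label{weighted}
\begin{aligned}
&\sup_{t\geq0}\,(t+\e)\Big(\|\na u\|_{L^2}^2+\frac1\e\iint|v-u|^2f\,dxdv\Big)\\
&\qquad+\int_0^\infty(t+\e)\big(\|\dot u\|_{L^2}^2+\|\na^2u\|_{L^2}^2\big)\,dt\leq C.
\end{aligned}
\end{equation}
\end{thm}

On the torus this gives exponential relaxation for large data, provided that $\e$ is small.

\begin{cor}\label{cor:decay}
Under the assumptions of Theorem \ref{thm:bound}, let $\Omega=\T^2$, $\e\leq\e_0$ and $U=\int(u_0+j_0)\,dx\big/\int(1+\rho_0)\,dx$. There exist $\rho_\infty\in L^\infty(\T^2)$ and $c,C>0$, with $c,C$ depending only on $M$, such that for all $t\geq0$,
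\[
\|u(t)-U\|_{L^2}^2+\iint|v-U|^2f(t)\,dxdv+W_2\big(\rho(t,\cdot+tU),\rho_\infty\big)^2\leq Ce^{-ct}.
\]
\end{cor}

For general data there is an initial layer, during which the two phases exchange momentum. The initial velocity of the limit is therefore not $u_0$. It is the unique divergence free field $u_*\in L^2$ such that
\begin{equation}\label{ustar}
\int(1+\rho_0)u_*\cdot\varphi\,dx=\int(u_0+j_0)\cdot\varphi\,dx\quad\text{for all }\varphi\in L^2\text{ with }\dive\varphi=0.
\end{equation}
The next theorem answers the question above.

\begin{thm}\label{thm:limit}
Let $\Omega=\R^2$ and $\delta=1$. Fix any data \eqref{data}, and let $(f^\e,u^\e)$ be the solution of \eqref{VNS}. Let $(\bar\rho,\bar u)$ be Lions's weak solution of \eqref{INS} with $\bar\delta=1$ and initial data $(\rho_0,u_*)$. Then for all $T,\tau,R>0$,
\[
\lim_{\e\to0}\Big(\sup_{0\leq t\leq T}\|\rho^\e-\bar\rho\|_{L^2(\R^2)}+\sup_{t\geq\tau}\|u^\e-\bar u\|_{L^4(B_R)}+\sup_{t\geq\tau}\iint|v-u^\e|^2f^\e\,dxdv\Big)=0.
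\]
\end{thm}

Our last result gives a rate. It covers dimension three and a vanishing fluid density. Let $b=\pa_t\bar u+\bar u\cdot\na\bar u$. We call a solution of \eqref{INS} on $(0,T]\times\T^d$ a \emph{strong solution} with data $(\rho_0,u_0)$ if, for some $N<\infty$,
\begin{equation}\label{strong}
\|\bar u\|_{L^\infty_TH^1\cap L^2_TH^2}+\|\na\bar u\|_{L^1_TL^\infty}+\big\|\sqrt{\bar\delta+\bar\rho}\,b\big\|_{L^2_TL^2}+\|\sqrt t\,\na b\|_{L^2_TL^2}\leq N,
\end{equation}
and if, $\bar X$ being the flow of $\bar u$, we have $\bar\rho(t,\bar X)=\rho_0$ and $\bar u(t,\bar X)\to u_0$ in $L^2((\bar\delta+\rho_0)dx)$ as $t\to0$. By \cite{DM}, such a solution exists for every bounded $\rho_0\geq0$ of positive mass and every divergence free $u_0\in H^1$. It is global if $d=2$. If $d=3$, it exists for a short time, and globally for small velocities.

\begin{thm}\label{thm:rate}
Let $\Omega=\T^d$, $d=2,3$, $\delta\in(0,1]$ and $\bar\delta\in[0,\delta]$. Assume (H) and
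\begin{equation}\label{prepared}
\int\rho_0\,dx\geq M^{-1},\qquad\iint|v-u_0(x)|^2f_0\,dxdv\leq M\e.
\end{equation}
Let $(\bar\rho,\bar u)$ be a strong solution of \eqref{INS} on $[0,T]$ with data $(\rho_0,u_0)$. There exist $\e_0,C>0$ depending only on $M,N,T$ such that, if $\e+\delta-\bar\delta\leq\e_0$, every solution of \eqref{VNS} satisfies $\|\rho\|_{L^\infty_TL^\infty}+\|u\|_{L^\infty_TH^1}\leq C$ and
\begin{equation}\label{rate}
\sup_{0<t\leq T}\Big(W_2(\rho,\bar\rho)^2+\iint|v-\bar u|^2f\,dxdv\Big)+\int_0^T\|u-\bar u\|_{H^1}^2\,dt\leq C(\e+\delta-\bar\delta).
\end{equation}
\end{thm}

\begin{rmk}
\begin{itemize}
\item[(1)] None of these results requires smallness of the data, or regularity or positivity of $\rho_0$. The constants do not depend on $\|f_0\|_{L^\infty}$.

\item[(2)] Let $\mathcal O\subset\T^2$ have positive measure, let $u_0\in H^1(\T^2)$ be divergence free, and take
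\[
f_0(x,v)=\mathbf 1_{\mathcal O}(x)\,\frac1{2\pi\e}\exp\Big(-\frac{|v-w_0(x)|^2}{2\e}\Big),\qquad w_0=e^{\e\Delta}u_0.
\]
Then (H) and \eqref{prepared} hold uniformly in $\e$. Theorem \ref{thm:rate} with $\bar\delta=0$ gives $W_2(\rho(t),\mathbf 1_{\bar X(t,\mathcal O)})\leq C\sqrt{\e+\delta}$ on any bounded time interval. Thus Lions's density patch in vacuum describes a cloud of fine particles in a light viscous fluid. No relation between $\e$ and $\delta$ is needed.

\item[(3)] The power of $\e$ in \eqref{rate} cannot be improved under \eqref{prepared}, as one sees by letting $t\to0$ in this example with $\bar\delta=\delta$.

\item[(4)] We do not treat unprepared data when $d=3$ or $\delta\to0$. Nor do we know whether Corollary \ref{cor:decay} holds for every $\e$.
\end{itemize}
\end{rmk}

\subsection{Sketch of the proof}

The approach comes from \cite{HSWZ1}. There the momentum equation is read as a Stokes system with force $-\rho\dot u$. The acceleration $\dot u$ is estimated with weight $\rho$, using algebraic cancellations for trace free $2\times2$ matrices. The Lipschitz bound is then recovered from the pointwise inequality
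\begin{equation}\label{HSWZ}
|\na u(x)|\leq Cr^{-1}\|\na u\|_{L^2}+C\int_{B(x,r)}\frac{|\rho\dot u(y)|}{|x-y|}\,dy,
\end{equation}
in which the radius $r$ is free. Only an upper bound on $\rho$ is used.

The drag force has the same structure: $F=-\int af\,dv$, where $a=(u-v)/\e$ is the acceleration of a particle. However, the upper bound on $\rho$ is no longer given. We obtain it by a continuity argument for
\begin{equation}\label{Lambda}
\Lambda(t)=\e\int_0^t\|\na u(s)\|_{L^\infty}^2\,ds.
\end{equation}

First, since $\dive u=0$, the particle flow compresses volumes only at second order in $\na u$. As a result $\rho$ is bounded whenever $\Lambda$ is small, however large $\int\|\na u\|_{L^\infty}dt$ may be (Lemma \ref{lem:density}).

Second, let $D$ be the energy dissipation and $H=\delta\|\dot u\|_{L^2}^2+\iint|a|^2f$. Testing by $\dot u$ gives, in dimension two,
\[
D'+H\leq C(D+\Lambda')D
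\]
(Lemma \ref{lem:energy}). No velocity moment appears, and the only error due to the slip of the particles involves the same quantity $\Lambda$. Since $D$ is integrable in time, this estimate closes for large data.

Third, a parabolic version of \eqref{HSWZ} (Lemma \ref{lem:Lip}) bounds $\Lambda$ in terms of the force. For unprepared data the previous estimates give only $\Lambda\leq C$, because they allow energy to concentrate at length $\sqrt\e$ during a time of order $\e$. We exclude this by an $L^4$ estimate up to time $c\e|\ln\e|$. After that time the weight $t+\e$ in \eqref{weighted} provides smallness. This gives $\Lambda\leq C|\ln\e|^{-1/10}$.

For Theorem \ref{thm:limit}, we also have to show that the limit starts with the energy of $u_*$, so that the uniqueness theorem of \cite{HSWZ2} applies. For Theorem \ref{thm:rate}, we include a relative energy estimate in the continuity argument.

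\medskip
\noindent{\bf Notations.}
\begin{itemize}
\item[(1)] $L^p_TY=L^p(0,T;Y)$, $B_R=\{|x|<R\}$, and $\PP$ is the Leray projector. Matrices carry the Frobenius norm, and $(\na u)_{ik}=\pa_ku^i$.
\item[(2)] $W_2$ is the quadratic Wasserstein distance between measures of equal mass.
\item[(3)] For a function $\phi$ of the initial position and velocity of a particle, $\la\phi\ra=\iint\phi f_0\,dxdv$ and $[\phi]_p=\la|\phi|^p\ra^{1/p}$.
\item[(4)] The letters $C,c$ denote positive constants which depend only on $M$ unless otherwise stated.
\end{itemize}

\section{Some properties of the particle flow}

\subsection{Solutions for fixed parameters}\label{sec:fixed}

In this subsection $\e$ and $\delta$ are fixed, and no bound is claimed to be uniform. A Leray solution is a finite energy weak solution of \eqref{VNS} in which $f$ is a renormalized solution of the Vlasov equation and $u$ is a Leray solution of the Navier-Stokes equations with force $F$. We use the following known facts; see \cite{HMMM} for $d=2$ and \cite{BDGM,HMM} for $\T^3$. For data \eqref{data}, global Leray solutions exist and satisfy $u\in L^1_TL^\infty$ for all $T$. Moreover, $f(t)$ is the image of $f_0$ under the flow
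\begin{equation}\label{char}
X'=V,\qquad V'=a:=\frac{u(t,X)-V}{\e},\qquad (X,V)|_{t=0}=(x,v).
\end{equation}
On the torus we lift $X$ to $\R^d$. We have $f(t,X,V)=e^{dt/\e}f_0(x,v)$ and
\begin{equation}\label{V}
V(t)=e^{-t/\e}v+\frac1\e\int_0^te^{-(t-s)/\e}u(s,X(s))\,ds.
\end{equation}
Hence $(1+|v|)^kf\in L^\infty_T(L^1\cap L^\infty)$ for all $k,T$. In particular $F\in L^\infty_TL^2$, and $|F|/(1+|u|)$ is bounded on $[0,T]\times\Omega$. The classical theory of the Navier-Stokes equations with a given force now provides $T^*\in(0,\infty]$ such that
\begin{equation}\label{reg}
u\in C([0,T];H^1)\cap L^2_TH^2,\quad\pa_tu\in L^2_TL^2,\quad\na u\in L^2_TC_b\qquad\text{for all }T<T^*.
\end{equation}
If $d=2$, then $T^*=\infty$. If $d=3$ and $T^*<\infty$, then $\|\na u(t)\|_{L^2}$ is unbounded as $t\to T^*$. We always work on $[0,T^*)$. There the flow \eqref{char} is of class $C^1$ in $(x,v)$. Since the velocity moments of $f$ are bounded in $x$, the chain rule along almost every trajectory holds for functions in $H^1_{t,x}$, by approximation.

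We will often use the following consequences of H\"older's inequality:
\begin{equation}\label{Holder}
[h(X)]_p\leq\|\rho\|_{L^\infty}^{1/p}\|h\|_{L^p},\qquad\|F\|_{L^p}\leq\|\rho\|_{L^\infty}^{1-1/p}[a]_p.
\end{equation}
Note also that $\int F\cdot h\,dx=-\la a\cdot h(X)\ra$.

\subsection{Bound of the density}

We split the particles into monokinetic phases. For $\xi\in\R^d$, put
\[
X^\xi(t,x)=X(t,x,w_0(x)+\xi),\qquad h_0(x,\xi)=f_0(x,w_0(x)+\xi).
\]
Let $h(t,\cdot,\xi)$ be the image of $h_0(\cdot,\xi)$ under $X^\xi(t,\cdot)$. Then $\rho=\int h\,d\xi$.

\begin{lem}\label{lem:density}
Assume (H) and $\kappa:=\e\|\na w_0\|_{L^\infty}+\Lambda(T)^{1/2}\leq1/4$. Then for all $t\leq T$ and $\xi\in\R^d$, the map $X^\xi(t,\cdot)$ is a diffeomorphism of $\Omega$, and
\begin{equation}\label{Jac}
e^{-5\kappa}\leq\det\na_xX^\xi\leq e^{5\kappa}.
\end{equation}
Consequently $h(t,x,\xi)\leq e^{5\kappa}g(\xi)$ and $\|\rho(t)\|_{L^\infty}\leq e^{5\kappa}\|g\|_{L^1}$.
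\end{lem}

Bounds of $\rho$ by a change of variables along the characteristics are used in \cite{Ho,HMM,HM}. The Riccati equation below, and the fact that inertial particles are compressed at second order in $\na u$, are familiar in the physics literature \cite{M,FFS}.

\begin{proof}
Fix $x,\xi$, and let $J=\na_xX^\xi$ and $A=\na u(t,X^\xi)$. Then
\[
\e J''+J'=AJ,\qquad J(0)=I,\qquad J'(0)=\na w_0(x).
\]
As long as $J$ is invertible, $B=J'J^{-1}$ solves
\begin{equation}\label{Riccati}
\e B'+B+\e B^2=A.
\end{equation}
While $\e|B|\leq1/2$, this gives $\e|B|'\leq|A|-|B|/2$, so that
\[
|B(t)|\leq e^{-\frac t{2\e}}|B(0)|+\frac1\e\int_0^te^{-\frac{t-s}{2\e}}|A(s)|\,ds.
\]
By the Cauchy-Schwarz and Young inequalities,
\begin{equation}\label{B}
\e|B(t)|\leq\kappa,\qquad\e\int_0^t|B|^2\,ds\leq4\kappa^2.
\end{equation}
Since $\kappa<1/2$ and $J'=BJ$, a continuity argument shows that $J$ is invertible and \eqref{B} holds on all of $[0,T]$.

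Now we take the trace of \eqref{Riccati}. As $\tr A=0$,
\[
\ln\det J(t)=\int_0^t\tr B\,ds=\e\tr B(0)-\e\tr B(t)-\e\int_0^t\tr(B^2)\,ds.
\]
The modulus of the right hand side is at most $2\sqrt d\,\kappa+4\kappa^2\leq5\kappa$. This proves \eqref{Jac}. By \eqref{B}, $J(t)^{-1}$ is bounded uniformly in $x$. Hence $X^\xi(t,\cdot)$ is a diffeomorphism of $\R^d$ by Hadamard's theorem. In the periodic case it commutes with integer translations, so it is a diffeomorphism of $\T^d$. The last assertions follow from $h(t,X^\xi,\xi)\det J=h_0\leq g(\xi)$.
\end{proof}

\section{Uniform estimates}

\subsection{A priori energy estimates}

We introduce
\[
E=\tfrac12\big(\delta\|u\|_{L^2}^2+[V]_2^2\big),\qquad D=\|\na u\|_{L^2}^2+\e[a]_2^2,\qquad H=\delta\|\dot u\|_{L^2}^2+[a]_2^2.
\]
Multiplying the fluid equation by $u$ and $V'=a$ by $V$, we get
\begin{equation}\label{energy}
E'+D=0,\qquad\text{hence}\qquad\sup_tE(t)+\int_0^{T^*}D\,dt\leq C.
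\end{equation}
The use of $D$ as a higher order energy is due to \cite{LSZ}; see also \cite{D,DS}. We estimate it with the multiplier $\dot u$ and the Hardy space bound for the pressure term, as is done for \eqref{INS} in \cite{LuSZ,HSWZ1}.

\begin{lem}\label{lem:energy}
Assume $\rho\leq\rho_*$ on $[0,T]\times\Omega$. There exists $C_1\geq1$ depending only on $\rho_*$ such that, a.e. on $[0,T]$,
\begin{align}
&\|\na^2u\|_{L^2}^2+\|\na P\|_{L^2}^2\leq C_1H,\label{Stokes}\\
&D'+H\leq C_1(D+\Lambda')D\qquad\text{if }\Omega=\R^2\text{ or }\T^2,\label{D2}\\
&D'+H\leq C_1(D^2+\Lambda')D\qquad\text{if }\Omega=\T^2\text{ or }\T^3.\label{D3}
\end{align}
\end{lem}

\begin{proof}
By orthogonality, $\|\Delta u\|_{L^2}^2+\|\na P\|_{L^2}^2=\|F-\delta\dot u\|_{L^2}^2$. Thus \eqref{Stokes} follows from \eqref{Holder} and $\delta\leq1$.

Multiplying the fluid equation by $\dot u$ gives
\[
\frac12\frac d{dt}\|\na u\|_{L^2}^2+\delta\|\dot u\|_{L^2}^2=I-\la a\cdot\dot u(X)\ra,\qquad I:=\int(\Delta u-\na P)\cdot(u\cdot\na u)\,dx.
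\]
Next we differentiate $\e a=u(t,X)-V$. Since $V=u(X)-\e a$,
\[
\e a'+a=\dot u(X)-\e(a\cdot\na)u(X).
\]
We multiply this by $a$, integrate against $f_0$, and add the result to the previous identity. The terms $\la a\cdot\dot u(X)\ra$ cancel, and we obtain
\begin{equation}\label{identity}
\tfrac12D'+H=I-\e\big\la a\cdot(a\cdot\na)u(X)\big\ra.
\end{equation}
The last term is bounded by
\[
\e\|\na u\|_{L^\infty}[a]_2^2\leq\tfrac14[a]_2^2+\e^2\|\na u\|_{L^\infty}^2[a]_2^2\leq\tfrac14H+\Lambda'D.
\]

It remains to estimate $I$. Integration by parts gives
\[
I=-\int\pa_ku^l\,\pa_lu^i\,\pa_ku^i\,dx+\int P\tr\big((\na u)^2\big)\,dx.
\]
If $d=2$, the square of the trace free matrix $\na u$ is $-\det\na u$ times the identity. So the first integrand vanishes, and $I=-2\int P\det\na u\,dx$. By Lemma \ref{lem:Wente} and \eqref{Stokes}, $|I|\leq CH^{1/2}D$. This proves \eqref{D2}.

On the torus, $I$ is unchanged if a constant is subtracted from $u$. With $u_\Omega=\int u\,dx$, we get for $d=2,3$
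\[
|I|\leq CH^{1/2}\|u-u_\Omega\|_{L^6}\|\na u\|_{L^3}\leq CH^{3/4}D^{3/4}\leq\tfrac14H+CD^3.
\]
This proves \eqref{D3}.
\end{proof}

\subsection{$L^\infty$ bound of $\na u$}

Let $G=F-\delta u\cdot\na u$, so that $\delta\pa_tu-\Delta u+\na P=G$. On the torus we regard $G$ as a periodic function on $\R^d$. The following lemma is a parabolic form of \eqref{HSWZ}, uniform in $\delta$.

\begin{lem}\label{lem:Lip}
Let $0<r\leq1$. For a.e. $t>\delta r^2$ and all $x$,
\begin{equation}\label{pointwise}
|\na u(t,x)|\leq Cr^{-\frac d2}\|\na u(t-\delta r^2)\|_{L^2}+C\int_0^{r^2}\!\!\int_{\R^d}\frac{|G(t-\delta s,y)|}{(\sqrt s+|x-y|)^{d+1}}\,dyds.
\end{equation}
Moreover, for $d<q<\infty$,
\begin{equation}\label{Lip}
\|\na u\|_{L^2_TL^\infty}\leq C\big(\|u_0\|_{H^{d/2}}+r^{-\frac d2}\|\na u\|_{L^2_TL^2}+r^{1-\frac dq}\|G\|_{L^2_TL^q}\big).
\end{equation}
The constants depend only on $d$ and $q$.
\end{lem}

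\begin{proof}
Duhamel's formula on $[t-\delta r^2,t]$ reads
\[
\na u(t)=e^{r^2\Delta}\na u(t-\delta r^2)+\int_0^{r^2}\na e^{s\Delta}\PP G(t-\delta s)\,ds.
\]
We have $\|e^{r^2\Delta}\|_{L^2\to L^\infty}\leq Cr^{-d/2}$, and the kernel of $\na e^{s\Delta}\PP$ on $\R^d$ is bounded by $C(\sqrt s+|x|)^{-d-1}$. This gives \eqref{pointwise}.

By H\"older's inequality, the integral over $y$ in \eqref{pointwise} is at most $Cs^{-\frac12-\frac d{2q}}\|G(t-\delta s)\|_{L^q(\Omega)}$ for $s\leq1$. Minkowski's inequality then gives the bound \eqref{Lip} on $(\delta r^2,T)$. For $t\leq\delta r^2$, we use Duhamel's formula on $[0,t]$. The integral term is estimated in the same way, and the term $\na e^{t\Delta/\delta}u_0$ is bounded by Lemma \ref{lem:heat}.
\end{proof}

\subsection{Proof of the global bounds in dimension two}

In this subsection $d=2$ and $\delta=1$.

\begin{proof}[Proof of Theorem \ref{thm:bound}]
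We take $\e_0$ so small that $M\sqrt{\e_0}\leq1/8$. Let $T<\infty$ be such that $\Lambda(T)\leq1/64$. We shall prove
\begin{equation}\label{goal}
\Lambda(T)\leq C|\ln\e|^{-\frac1{10}}
\end{equation}
with $C$ independent of $T$. All estimates below are on $[0,T]$. By Lemma \ref{lem:density}, we have $\rho\leq4M$ there.
\smallskip

{\bf Step 1. Weighted energy estimate.} By \eqref{D2},
\[
\big((t+\e)D\big)'+(t+\e)H\leq D+C(D+\Lambda')(t+\e)D.
\]
Moreover $\e D(0)=\e\|\na u_0\|_{L^2}^2+[u_0(x)-v]_2^2\leq C$. So \eqref{energy} and Gr\"onwall's inequality give
\begin{equation}\label{tD}
\sup_{t\leq T}\,(t+\e)D(t)+\int_0^T(t+\e)H\,dt\leq C.
\end{equation}

{\bf Step 2. Two $L^4$ estimates.} Let $y(t)=\|u(t)\|_{L^4}+[V(t)]_4$. By \eqref{Holder},
\begin{equation}\label{a4}
\|F\|_{L^4}+[a]_4\leq C\e^{-1}y.
\end{equation}

If $\Omega=\T^2$, we first make the Galilean change of variables $(x,v,u)\mapsto(x-tU,v-U,u-U)$, with $U$ as in Corollary \ref{cor:decay}. Since $|U|\leq C$, the condition (H) is preserved with the same $g$ and a larger constant. The total momentum $u_\Omega+\la V\ra$ is conserved and now vanishes. Hence
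\[
(1+\la1\ra)u_\Omega=\la u_\Omega-u(X)\ra+\e\la a\ra.
\]
By Poincar\'e's inequality and $V=u(X)-\e a$, we deduce
\begin{equation}\label{Poincare}
\|u\|_{H^1}^2+[V]_2^2\leq CD\qquad\text{if }\Omega=\T^2.
\end{equation}

On both domains, Ladyzhenskaya's inequality, \eqref{energy} and \eqref{tD} now give $\|u\|_{L^4}\leq CD^{1/4}\leq C(t+\e)^{-1/4}$. We insert this in \eqref{V} and use $t+\e\leq(s+\e)(1+(t-s)/\e)$ to get
\begin{equation}\label{y1}
y(t)\leq C(t+\e)^{-1/4}.
\end{equation}

On the other hand, $e^{t\Delta}\PP$ is uniformly bounded on $L^4$. Duhamel's formula for $u$, the equation $V'=a$ and \eqref{a4} yield
\[
y(t)\leq C+C\int_0^t\big(\e^{-1}+\|\na u\|_{L^\infty}\big)y\,ds.
\]
Since $\|\na u\|_{L^\infty}\leq\e^{-1}+\Lambda'$, it follows that $y(t)\leq Ce^{C_2t/\e}$ with $C_2=C_2(M)>0$. Thus $y\leq C\e^{-1/8}$ for $t\leq\e|\ln\e|/(8C_2)$. For larger times we use \eqref{y1}. Altogether,
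\begin{equation}\label{eta}
\eta:=\e^{1/4}\sup_{t\leq T}y(t)\leq C|\ln\e|^{-1/4}.
\end{equation}

{\bf Step 3. Estimate of $\Lambda$.} By \eqref{Holder}, interpolation and \eqref{a4},
\[
\|F\|_{L^{8/3}}^2\leq C[a]_2[a]_4\leq C\e^{-1}H^{1/2}y.
\]
By \eqref{y1} and the definition of $\eta$, we have $y^2\leq C\eta\e^{-1/4}(t+\e)^{-1/4}$. So \eqref{tD} gives
\begin{align*}
\|F\|_{L^2_TL^{8/3}}^2&\leq\frac C\e\Big(\int_0^T(t+\e)H\,dt\Big)^{\frac12}\Big(\int_0^T\frac{y^2}{t+\e}\,dt\Big)^{\frac12}\\
&\leq\frac C\e\Big(\eta\e^{-\frac14}\int_0^\infty(t+\e)^{-\frac54}\,dt\Big)^{\frac12}\leq C\e^{-\frac54}\eta^{\frac12}.
\end{align*}
Next, $\|u\|_{L^{8/3}}^2\leq\|u\|_{L^2}\|u\|_{L^4}\leq C\eta\e^{-1/4}$. Hence
\[
\|u\cdot\na u\|_{L^2_TL^{8/3}}^2\leq C\eta\e^{-\frac14}\cdot\e^{-1}\Lambda(T)\leq C\e^{-\frac54}\eta.
\]
By \eqref{eta}, the number $\Gamma=\|G\|_{L^2_TL^{8/3}}$ therefore satisfies $\Gamma^2\leq C\e^{-5/4}|\ln\e|^{-1/8}$. We apply \eqref{Lip} with $q=8/3$ and $r=(1+\Gamma)^{-4/5}$. Using \eqref{energy}, we obtain
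\[
\Lambda(T)\leq C\e\big(1+r^{-1}+r^{1/4}\Gamma\big)^2\leq C\e(1+\Gamma)^{8/5}\leq C|\ln\e|^{-\frac1{10}}.
\]
This is \eqref{goal}.

Finally, we decrease $\e_0$ so that the right hand side of \eqref{goal} is at most $1/128$. By \eqref{reg}, $\Lambda$ is continuous on $[0,\infty)$, and $\Lambda(0)=0$. Hence \eqref{goal} holds for all $T$. Now \eqref{rho-bound} follows from Lemma \ref{lem:density}, and \eqref{weighted} follows from \eqref{tD} and \eqref{Stokes}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:decay}]
We work in the moving frame of Step 2. By \eqref{Poincare}, $E\leq CD$. So \eqref{energy} gives $E(t)\leq Ce^{-ct}$. Since $X'=V$, the positions $X(t)$ converge in $L^2(f_0\,dxdv)$ to some $X_\infty$, and $[X(t)-X_\infty]_2^2\leq Ce^{-ct}$. Let $\rho_\infty$ be the image of $f_0$ under $X_\infty$. Then $W_2(\rho(t),\rho_\infty)^2\leq Ce^{-ct}$, and $\rho_\infty$ is bounded by \eqref{rho-bound}.
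\end{proof}

\section{The limit for general data}

We use the following theorem of Hao, Shao, Wei and Zhang \cite{HSWZ2}. Suppose that the initial density on $\R^2$ is bounded above and below by positive constants, and that the initial velocity is divergence free and in $L^2(\R^2)$. Then the inhomogeneous Navier-Stokes equations have exactly one weak solution in the sense of Lions, that is, a weak solution with bounded density and with velocity in $L^\infty(\R^+;L^2)\cap L^2(\R^+;\dot H^1)$ which satisfies the energy inequality starting from $t=0$.

\begin{proof}[Proof of Theorem \ref{thm:limit}]
The data satisfy (H) with $w_0=0$, $g(v)=C(1+|v|)^{-3}$ and a fixed $M$. The third term in the statement tends to zero by \eqref{weighted}. For the other two, it suffices to show that every sequence $\e\to0$ has a subsequence which converges in the stated sense to a weak solution of Lions with data $(\rho_0,u_*)$.
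\smallskip

{\bf Step 1. Compactness of the velocity.} By \eqref{energy}, $u^\e$ is bounded in $L^\infty(\R^+;L^2)\cap L^2(\R^+;\dot H^1)$. By \eqref{weighted}, for $0<\tau<T$ it is also bounded in
\[
L^\infty(\tau,T;H^1)\cap L^2(\tau,T;H^2)\cap H^1(\tau,T;L^2).
\]
By the Aubin-Lions lemma, a subsequence converges to some $\bar u$ in $C([\tau,T];L^4(B_R))$ for all $\tau,T,R$. In view of \eqref{y1}, the convergence is uniform for $t\geq\tau$. By the energy bound it also holds in $L^2((0,T)\times B_R)$. The limit inherits all these bounds. In particular,
\begin{equation}\label{limit-bounds}
\bar u\in L^4(\R^+\times\R^2),\qquad\na\bar u\in L^2(\R^+\times\R^2),\qquad t\|\na\bar u(t)\|_{L^2}^2\leq C.
\end{equation}
We also record that, by \eqref{energy},
\begin{equation}\label{slip}
\int_0^\infty[V^\e-u^\e(X^\e)]_2^2\,dt\leq C\e.
\end{equation}

{\bf Step 2. Strong convergence of the density.} Let $h^\e(t,x,\xi)$ be as in Lemma \ref{lem:density}, so that $h^\e(0)=f_0$. Let $\mathcal H=L^2(g(\xi)^{-1}dxd\xi)$. Since $f_0\leq g$, we have $f_0\in\mathcal H$. By \eqref{Jac} and \eqref{goal},
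\begin{equation}\label{h-norm}
0\leq h^\e\leq4g,\qquad\sup_{t\geq0}\|h^\e(t)\|_{\mathcal H}\leq(1+o(1))\|f_0\|_{\mathcal H}.
\end{equation}
For $\psi\in C_c^\infty(\R^2\times\R^2)$,
\[
\frac d{dt}\iint h^\e\psi\,dxd\xi=\la V^\e\cdot\na_x\psi(X^\e,v)\ra.
\]
The right hand side is bounded. By \eqref{slip}, it differs from $\iint h^\e u^\e\cdot\na_x\psi\,dxd\xi$ by a term which tends to zero in $L^2(\R^+)$. Along a further subsequence, $h^\e(t)$ therefore converges weakly in $\mathcal H$, uniformly on bounded time intervals, to a solution $\bar h$ of
\[
\pa_t\bar h+\bar u\cdot\na_x\bar h=0,\qquad\bar h(0)=f_0.
\]
We apply the DiPerna-Lions theory \cite{DL} for almost every $\xi$. It shows that $\bar h\in C([0,\infty);\mathcal H)$ and $\|\bar h(t)\|_{\mathcal H}=\|f_0\|_{\mathcal H}$. Together with \eqref{h-norm}, this implies $h^\e\to\bar h$ in $C([0,T];\mathcal H)$. Put $\bar\rho=\int\bar h\,d\xi$. Then
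\[
\sup_{t\leq T}\|\rho^\e-\bar\rho\|_{L^2}\leq\|g\|_{L^1}^{1/2}\sup_{t\leq T}\|h^\e-\bar h\|_{\mathcal H}\to0.
\]
Moreover, $\bar\rho\in C([0,\infty);L^2)$ is a bounded solution of the first equation of \eqref{INS} with initial value $\rho_0$.
\smallskip

{\bf Step 3. The momentum equation.} Let $\varphi\in C_c^\infty([0,\infty)\times\R^2)$ be divergence free. The drag cancels in the total momentum, so that
\begin{align*}
\frac d{dt}\Big(\int u^\e\cdot\varphi\,dx+\la V^\e\cdot\varphi(X^\e)\ra\Big)
={}&\int\big(u^\e\cdot\pa_t\varphi+(u^\e\otimes u^\e-\na u^\e):\na\varphi\big)\,dx\\
&+\big\la V^\e\cdot\pa_t\varphi(X^\e)+V^\e\otimes V^\e:\na\varphi(X^\e)\big\ra.
\end{align*}
We integrate in time. By \eqref{slip}, replacing $V^\e$ by $u^\e(X^\e)$ on the right hand side produces an error $O(\sqrt\e)$. By Steps 1 and 2 we can then pass to the limit. With $\sigma=1+\bar\rho$, this gives the weak form of the momentum equation of \eqref{INS}, with density $\sigma$ and initial momentum $u_0+j_0$. By \eqref{ustar}, this initial momentum can be replaced by $\sigma_0u_*$, where $\sigma_0=1+\rho_0$.
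\smallskip

{\bf Step 4. The energy at $t=0$.} For positive times, $\pa_t\bar u$ and $\na^2\bar u$ are locally square integrable with values in $L^2$. So we may test the momentum equation by $\bar u$ and the continuity equation by $|\bar u|^2/2$. This gives
\begin{equation}\label{energy-st}
\frac12\int\sigma|\bar u|^2(t)\,dx+\int_s^t\|\na\bar u\|_{L^2}^2\,dt'=\frac12\int\sigma|\bar u|^2(s)\,dx,\qquad0<s<t.
\end{equation}
By Step 3 and a density argument, for $s>0$ and every divergence free $\varphi\in H^1$,
\begin{equation}\label{trace}
\Big|\int\big(\sigma\bar u(s)-\sigma_0u_*\big)\cdot\varphi\,dx\Big|\leq\omega(s)\sqrt s\,\|\na\varphi\|_{L^2},
\end{equation}
where $\omega(s)=\|\sigma\bar u\otimes\bar u-\na\bar u\|_{L^2((0,s)\times\R^2)}$. By \eqref{limit-bounds}, $\omega(s)\to0$ as $s\to0$.

The function $\sigma(s)-\sigma_0$ is bounded and tends to zero in $L^2$. Thus \eqref{trace} shows that every weak $L^2$ limit point of $\bar u(s)$ as $s\to0$ satisfies \eqref{ustar}. Hence $\bar u(s)\rightharpoonup u_*$. Now we take $\varphi=\bar u(s)$ in \eqref{trace} and use the last bound in \eqref{limit-bounds}:
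\[
\int\sigma|\bar u|^2(s)\,dx=\int\sigma_0u_*\cdot\bar u(s)\,dx+O(\omega(s))\longrightarrow\int\sigma_0|u_*|^2\,dx.
\]
Therefore \eqref{energy-st} holds for $s=0$ with the data $(\sigma_0,u_*)$. So $(\sigma,\bar u)$ is Lions's weak solution, and its uniqueness completes the proof.
\end{proof}

\section{The convergence rate}

\begin{proof}[Proof of Theorem \ref{thm:rate}]
We use only Sobolev inequalities which hold on both $\T^2$ and $\T^3$. Let $C_1$ be the constant of Lemma \ref{lem:energy} for $\rho_*=4M$, and put
\[
K=M^2+M+2N^2+1,\qquad\lambda_0=\min\Big\{\frac1{64},\frac1{4C_1}\Big\}.
\]
By \eqref{prepared}, $D(0)\leq K$. We assume $M\sqrt{\e_0}\leq1/8$. Let $T_1\leq T$, $T_1<T^*$, be such that
\begin{equation}\label{boot}
\Lambda(T_1)\leq\lambda_0,\qquad D\leq4K\ \text{ on }[0,T_1].
\end{equation}
We shall improve both bounds by a factor of two. All estimates below are on $[0,T_1]$, and the constants may depend on $M,N,T$.
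\smallskip

{\bf Step 1. Improvement of the bound on $\Lambda$.} Lemma \ref{lem:density} gives $\rho\leq4M$. By \eqref{D3} and \eqref{boot}, $\int_0^{T_1}H\,dt\leq C$. Since $[u(X)]_2\leq[V]_2+\e[a]_2\leq C$, Lemma \ref{lem:Poincare} and \eqref{Stokes} show that $u$ is bounded in $L^\infty_{T_1}H^1\cap L^2_{T_1}H^2$. Hence it is bounded in $L^\infty_{T_1}L^6\cap L^2_{T_1}L^8$. By \eqref{V} and Young's inequality,
\begin{equation}\label{V6}
\sup_{t\leq T_1}[V]_6\leq C,\qquad\int_0^{T_1}\e^2[a]_8^2\,dt\leq C.
\end{equation}
It follows that
\begin{equation}\label{a3}
\int_0^{T_1}[a]_{16/5}^2\,dt\leq\int_0^{T_1}[a]_2[a]_8\,dt\leq C\e^{-1}.
\end{equation}
Also $\|u\cdot\na u\|_{L^{16/5}}\leq C\|\na u\|_{L^\infty}$. So \eqref{Holder} and \eqref{boot} give $\|G\|_{L^2_{T_1}L^{16/5}}\leq C\e^{-1/2}$. We apply \eqref{Lip} with $q=16/5$ and $r=\e^{1/4}$:
\begin{equation}\label{Lambda-small}
\Lambda(T_1)^{1/2}\leq C\big(\sqrt\e\,r^{-3/2}+r^{1/16}\big)\leq C\e^{1/64}.
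\end{equation}

{\bf Step 2. Comparison of the flows.} Let
\[
z=u-\bar u,\qquad Z=X(t,x,v)-\bar X(t,x),\qquad\gamma(t)=\sqrt t\,\|b(t)\|_{H^1}.
\]
The maps $X$ and $\bar X$ send $f_0$ to $\rho$ and $\bar\rho$, which are both bounded by $4M$. By \eqref{strong} and Lemma \ref{lem:Poincare}, $\|\gamma\|_{L^2(0,T)}\leq C$.

First, $Z'=V-\bar u(\bar X)$ and \eqref{V6} give $[Z]_6\leq Ct$. For $\phi\in H^1$, Lemma \ref{lem:comp} then gives $[\phi(X)-\phi(\bar X)]_{3/2}\leq Ct\|\na\phi\|_{L^2}$. We interpolate with $[\phi(X)-\phi(\bar X)]_6\leq C\|\phi\|_{H^1}$ and get
\begin{equation}\label{short}
[\phi(X)-\phi(\bar X)]_2\leq Ct^{2/3}\|\phi\|_{H^1}\leq C\sqrt t\,\|\phi\|_{H^1}.
\end{equation}
In particular, $\beta(t):=[b(X)]_2\leq\|\sqrt{\bar\rho}\,b\|_{L^2}+C\gamma$ is bounded in $L^2(0,T_1)$.

Second, $Z'=z(X)-\e a+\bar u(X)-\bar u(\bar X)$. Since $\na\bar u\in L^1_TL^\infty$, Gr\"onwall's inequality and \eqref{a3} yield
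\begin{equation}\label{Z}
[Z(t)]_3\leq C\int_0^t\big(\|z\|_{H^1}+\e[a]_3\big)\,ds\leq C\sqrt t\,\big(\|z\|_{L^2_tH^1}+\sqrt\e\big).
\end{equation}
By Lemma \ref{lem:comp}, we deduce the trilinear estimate
\begin{equation}\label{trilinear}
\begin{aligned}
\Big|\int(\rho-\bar\rho)\,b\cdot z\,dx\Big|&\leq C[Z]_3\|\na(b\cdot z)\|_{L^{3/2}}\\
&\leq C\gamma\big(\|z\|_{L^2_tH^1}+\sqrt\e\big)\|z\|_{H^1}.
\end{aligned}
\end{equation}
It plays the role of the trilinear estimates of \cite{HSWZ1}. We measure the difference of the densities with an exponent larger than two, as in \cite{CSV}, which avoids a logarithmic loss.
\smallskip

{\bf Step 3. Relative energy estimate.} Let $Y=V-\bar u(X)=z(X)-\e a$ and
\[
\mathcal E=\tfrac12\big(\bar\delta\|z\|_{L^2}^2+[Y]_2^2\big).
\]
For $t>0$, the equations \eqref{VNS}, \eqref{INS} and \eqref{char} give
\begin{align*}
&Y'=a-b(X)-(Y\cdot\na)\bar u(X),\\
&\bar\delta(\pa_tz+u\cdot\na z+z\cdot\na\bar u)-\Delta z+\na(P-\bar P)=F+\bar\rho b-(\delta-\bar\delta)\dot u.
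\end{align*}
We test these by $Y$ and $z$ respectively and add. The terms $\la a\cdot z(X)\ra$ cancel, and we find
\begin{align*}
\mathcal E'+\|\na z\|_{L^2}^2+\e[a]_2^2={}&-\bar\delta\int(z\cdot\na\bar u)\cdot z\,dx-\big\la Y\cdot(Y\cdot\na)\bar u(X)\big\ra+\e\la a\cdot b(X)\ra\\
&-\int(\rho-\bar\rho)\,b\cdot z\,dx-(\delta-\bar\delta)\int\dot u\cdot z\,dx.
\end{align*}
The first two terms on the right are bounded by $2\|\na\bar u\|_{L^\infty}\mathcal E$, and the third by $\frac\e2[a]_2^2+\frac\e2\beta^2$. The fourth is estimated by \eqref{trilinear}. For the last one, note that $(\delta-\bar\delta)^2\|\dot u\|_{L^2}^2\leq(\delta-\bar\delta)H$. Furthermore, Lemma \ref{lem:Poincare} and $z(X)=Y+\e a$ give, for some $c>0$,
\[
2c\|z\|_{H^1}^2\leq\|\na z\|_{L^2}^2+\tfrac\e2[a]_2^2+\mathcal E.
\]
By Young's inequality, the function $Q(t)=\mathcal E(t)+c\|z\|_{L^2_tH^1}^2$ thus satisfies
\[
Q'\leq C\big(1+\|\na\bar u\|_{L^\infty}+\gamma^2\big)(Q+\e)+\e\beta^2+C(\delta-\bar\delta)H.
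\]
By \eqref{short} with $\phi=\bar u(t)$ and the initial condition for $\bar u$, we have $Q(0+)=\frac12[v-u_0(x)]_2^2\leq M\e$. Gr\"onwall's inequality gives
\begin{equation}\label{Q}
Q(t)\leq C(\e+\delta-\bar\delta)\qquad\text{on }(0,T_1].
\end{equation}

{\bf Step 4. Improvement of the bound on $D$.} Let $\tau=(64C_1K^2)^{-1}$. By \eqref{D3} and \eqref{boot},
\[
D(t)\leq e^{1/2}D(s)\leq2D(s)\qquad\text{if }0\leq s\leq t\leq\min\{s+\tau,T_1\}.
\]
For $t\leq\tau$ this gives $D(t)\leq2K$. For $t>\tau$ we average over $s\in[t-\tau,t]$. Since $D\leq2N^2+2\|\na z\|_{L^2}^2+\e H$, we get from \eqref{Q}
\[
D(t)\leq\frac2\tau\int_{t-\tau}^tD\,ds\leq4N^2+C(\e+\delta-\bar\delta).
\]
If $\e_0$ is small enough, this and \eqref{Lambda-small} show that $D\leq2K$ on $[0,T_1]$ and $\Lambda(T_1)\leq\lambda_0/2$.

The functions $D$ and $\Lambda$ are continuous on $[0,T^*)$. Hence \eqref{boot} holds for every $T_1\leq T$ with $T_1<T^*$. Since $\|\na u\|_{L^2}$ stays bounded, $T^*>T$, and we may take $T_1=T$. Finally, $W_2(\rho,\bar\rho)\leq[Z]_2\leq C[Z]_3$. So \eqref{rate} follows from \eqref{Z} and \eqref{Q}.
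\end{proof}

\appendix

\section{Technical lemmas}

The first lemma is Wente's inequality \cite{We}. It also follows from the Hardy space bound for Jacobians \cite{CLMS} and the embedding $\dot H^1\subset BMO$.

\begin{lem}\label{lem:Wente}
Let $\Omega=\R^2$ or $\T^2$, $u\in H^1(\Omega;\R^2)$ and $\na P\in L^2(\Omega)$. Then, with the integral understood as a duality pairing,
\[
\Big|\int P\det\na u\,dx\Big|\leq C\|\na P\|_{L^2}\|\na u\|_{L^2}^2.
\]
\end{lem}

\begin{lem}\label{lem:heat}
For $u_0\in H^{d/2}(\Omega)$, we have $\int_0^\infty\|\na e^{t\Delta}u_0\|_{L^\infty}^2\,dt\leq C\|u_0\|_{H^{d/2}}^2$.
\end{lem}

\begin{proof}
Let $c_k=2^{kd/2}\|\dot\Delta_ku_0\|_{L^2}$, where $\dot\Delta_k$ are the homogeneous dyadic blocks. By Bernstein's inequality, $\|\na e^{t\Delta}u_0\|_{L^\infty}\leq C\sum_k2^ke^{-c4^kt}c_k$. We square and integrate in time. The result is at most $C\sum_{k,l}2^{-|k-l|}c_kc_l\leq C\sum_kc_k^2$.
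\end{proof}

The next lemma is the periodic form of a weighted Poincar\'e inequality used in \cite{DM,HSWZ1}.

\begin{lem}\label{lem:Poincare}
Let $0\leq\varrho\leq4M$ on $\T^d$ and $\int\varrho\,dx\geq M^{-1}$. Then for $\phi\in H^1(\T^d)$,
\[
\|\phi\|_{H^1}\leq C\big(\|\na\phi\|_{L^2}+\|\sqrt\varrho\,\phi\|_{L^2}\big).
\]
\end{lem}

\begin{proof}
The mean $\phi_\Omega$ satisfies $M^{-1/2}|\phi_\Omega|\leq\|\sqrt\varrho\,\phi\|_{L^2}+2\sqrt M\|\phi-\phi_\Omega\|_{L^2}$. It remains to apply Poincar\'e's inequality.
\end{proof}

Estimates of the following kind were used for \eqref{VNS} in \cite{HMMM}.

\begin{lem}\label{lem:comp}
Suppose that $X$ and $\bar X$ send $f_0$ to densities on $\T^d$ which are bounded by $4M$. Let $1<s<\infty$ and $\frac1p=\frac1q+\frac1s\leq1$. Then for $\phi\in W^{1,s}(\T^d)$,
\[
[\phi(X)-\phi(\bar X)]_p\leq C[X-\bar X]_q\|\na\phi\|_{L^s},
\]
where $C$ depends only on $M$ and $s$.
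\end{lem}

\begin{proof}
Let $\mathcal M$ be the Hardy-Littlewood maximal operator. For $x,y$ outside a null set we have (see \cite{Ha})
\[
|\phi(x)-\phi(y)|\leq C|x-y|\big(\mathcal M|\na\phi|(x)+\mathcal M|\na\phi|(y)\big).
\]
We take $x=X$ and $y=\bar X$. The claim follows from H\"older's inequality, the bounds on the two densities, and the boundedness of $\mathcal M$ on $L^s$.
\end{proof}

\end{document}
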